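# Bounded product formulas for the Dunkl kernel and the Heckman–Opdam hypergeometric function

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every root system and every nonnegative multiplicity, we prove that the Dunkl kernel and the Heckman–Opdam hypergeometric function satisfy product formulas with real measures of uniformly bounded total variation. Hence Dunkl translations are uniformly bounded on $L^p$ for $1\le p\le\infty$. The Heckman–Opdam convolution makes the invariant $L^1$ functions a Banach algebra, whose spectrum is the Helgason–Johnson tube. For Weyl groups, the supports of the product measures satisfy Horn's inequalities.

## 1. Results

Let $R$ be a root system in an $n$-dimensional Euclidean space $V$, with reflection group $W$ and $W$-invariant multiplicity $k\ge0$. Write $\alpha(x)=\langle\alpha,x\rangle$, $\gamma=\sum_{\alpha>0}k_\alpha$ and $\rho=\frac12\sum_{\alpha>0}k_\alpha\alpha$. We treat two cases together.

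**(D)** $R$ is reduced, not necessarily crystallographic, $E$ is the Dunkl kernel, and
$$e_x(\lambda)=E(x,-i\lambda),\qquad m(x)=\prod_{\alpha>0}|\alpha(x)|^{2k_\alpha}.$$

**(H)** $R$ is crystallographic, possibly nonreduced, $F$ is the Heckman–Opdam hypergeometric function, and
$$e_x(\lambda)=F_{-i\lambda}(x),\qquad m(x)=\prod_{\alpha>0}|2\sinh(\alpha(x)/2)|^{2k_\alpha}.$$

We also write $m$ for the measure $m(x)\,dx$, and $\hat f(\lambda)=\int f(x)e_x(\lambda)\,dm(x)$.

The Helgason–Johnson theorem determines the bounded spherical functions on a symmetric space, that is, the spectrum of the algebra $L^1(K\backslash G/K)$. Narayanan, Pasquale and Pusti [NPP], and then Narayanan and Pasquale [NP], extended the boundedness criterion as part of an $L^1$ harmonic analysis on root systems. For general $k$, however, the algebra itself has been missing, because no product formula was known.

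**Theorem 1.** *In both cases, for all $x,y\in V$ there is a unique compactly supported real measure $\mu_{x,y}$, required to be $W$-invariant in case (H), such that*
$$e_x(\lambda)e_y(\lambda)=\int_V e_z(\lambda)\,d\mu_{x,y}(z)\qquad(\lambda\in V_{\mathbb C}).$$
*Its total variation is bounded by a constant depending only on $(R,k)$.*

If $V$ is the Lie algebra of a maximal torus of a compact connected group $G$ with Weyl group $W$, define the *Horn set*
$$H(x,y)=V\cap\big(\operatorname{Ad}(G)x+\operatorname{Ad}(G)y\big).$$

**Theorem 2.** *Let $W$ be a Weyl group and let all $k_\alpha>0$. Then $\operatorname{supp}\mu_{x,y}\subset H(x,y)$. If $R$ is irreducible and spans $V$, then $\mu_{x,y}$ is absolutely continuous if and only if $H(x,y)$ has nonempty interior.*

Put $\tau_xf(y)=\int f\,d\mu_{x,y}$ and $\widehat{f*g}=\hat f\hat g$, with $f,g$ invariant in case (H). In case (D), $\tau_x$ is the usual Dunkl translation.

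**Corollary 3.**

1. *The $\tau_x$ are bounded on $L^p(m)$, uniformly in $x$ and $1\le p\le\infty$. Young's inequality $\|f*g\|_s\le C\|f\|_p\|g\|_q$ holds for $1+\frac1s=\frac1p+\frac1q$.*
2. *In case (H), $L^1(m)^W$ is a commutative Banach algebra after rescaling the norm. Its characters are exactly the maps $f\mapsto\int fF_\zeta\,dm$ with $\zeta\in\operatorname{conv}(W\rho)+iV$.*

Dziubański and Hejna [DH] showed that uniform $L^1$-boundedness of the translations lowers the smoothness required in their Hörmander multiplier theorem from $s>n+2\gamma$ to $s>(n+2\gamma)/2$. That statement is now unconditional.

### Previous results

In the invariant setting, positive product formulas were known for symmetric spaces and in rank one [FK]. They were also known for series of type $B$ and $BC$ with geometric middle multiplicity [R3, R4, V], and for Bessel functions with $k=1$ [BBO]. Rösler [R1] proved Theorem 1 in case (D) for rank one, hence for $W=\mathbb Z_2^n$.

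For general $(R,k)$ in case (D), $\mu_{x,y}$ was known as a compactly supported distribution, with partial information on its support [AAS]. Translations were controlled on radial functions [R2, TX] and on sufficiently smooth, decaying functions [DH]. Their boundedness on $L^p$ for $p\ne2$ is stated as an open problem in [DH], and again in October 2026 in [HM]. The recent positive Laplace representation of McSwiggen and Sahi [MS] and the estimates of Langen [L] concern a single kernel, not products.

Positivity of $\mu_{x,y}$ fails in case (D) already in rank one [R1]. In the invariant setting positivity is conjectured [R2, RV], and we do not prove it.

### Method and credits

We argue by induction on the rank. On each frequency scale, the transform for $W$ is related to the transforms for parabolic subgroups by almost local kernels (§3). Passing to a subgroup and back costs a ratio of volumes. A support theorem (§4) shows that this ratio is bounded. The ratio is summable over scales smaller than the thickness of the support (§5). At larger scales, thinness of the support lets one frequency band control the whole norm (§6).

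Parabolic descent goes back to Harish-Chandra and is used for kernel asymptotics in [L]. Deriving $L^1$ bounds from $L^2$ bounds and supports is the method of [DH]. The cutoffs in §4 are Ehrenpreis's. Lemma 7 is modelled on Rotfel'd's determinant inequality, and the thinness argument on Triebel's trace theorems for porous sets.

## 2. Preliminaries

Let $x_+$ be the dominant point of $Wx$. Put $\operatorname{co}(x)=\operatorname{conv}(Wx)$ and $d(x,y)=\min_w|wx-y|=|x_+-y_+|$. Let $B_s$ be the closed ball of radius $s$ about $0$.

Set $r_0=\infty$ in (D) and $r_0=1$ in (H). **Throughout, $r$ is a real number with $0<r\le r_0$, and constants are independent of $r$.** The notation $\lesssim$ hides constants that are also independent of the points of $V$.

The Plancherel measure is $d\nu=c\prod_{\alpha>0}\theta_\alpha(\alpha(\lambda))\,d\lambda$. Here $\theta_\alpha(t)=|t|^{2k_\alpha}$ in (D), while in (H)
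$$\theta_\alpha(t)=\prod_\pm\frac{\Gamma(\pm2it/|\alpha|^2+\frac12k_{\alpha/2}+k_\alpha)}{\Gamma(\pm2it/|\alpha|^2+\frac12k_{\alpha/2})},$$
with $k_{\alpha/2}=0$ if $\alpha/2\notin R$. Put $\phi^\vee(z)=\int_V\phi\,\overline{e_z}\,d\nu$. In (H), $\hat f$ and $\phi^\vee$ depend only on the $W$-averages of $f$ and $\phi$.

Let $\mathcal P(\Gamma)$ consist of the functions $\int g(\xi)e^{-i\langle\lambda,\xi\rangle}d\xi$ with $g$ smooth and supported in the compact set $\Gamma$. Let $\mathcal P$ be the union of these spaces.

We use four facts. The root system need not span $V$; on $R^\perp$ everything is Euclidean.

**(F1)** The function $e_x$ is entire and $|e_x(\lambda)|\le C\exp\max_w\langle wx,\operatorname{Im}\lambda\rangle$. Thus $e_x\mathcal P(\Gamma)\subset\mathcal P(\Gamma+\operatorname{co}(x))$. For real $\lambda$ we have $\overline{e_x(\lambda)}=e_x(-\lambda)=e_{-x}(\lambda)$, and $x\mapsto e_x(\lambda)$ extends holomorphically to a fixed tube around $V$, where it is bounded by $Ce^{C|\lambda|}$.

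**(F2)** The transform is unitary from $L^2(m)$ onto $L^2(\nu)$, with inverse $\phi\mapsto\phi^\vee$. In (H) this refers to invariant functions.

**(F3)** Let $\Gamma$ be compact, convex and $W$-invariant. If $f$ is smooth and supported in $\Gamma$, then $\hat f\in\mathcal P(\Gamma)$. If $\phi\in\mathcal P(\Gamma)$, then $\phi^\vee$ is smooth and supported in $\Gamma$.

**(F4)** With $a=n+2\gamma+1$,
$$\int|e_x(\lambda)|^2(1+r|\lambda|)^{-a}\,d\nu(\lambda)\lesssim m(x+B_r)^{-1}.$$

For (F1) and (F2) see [J1] and [O, §§6, 9]. The first half of (F3) follows from (F1) and the rapid decay of $\hat f$ on $V$. We derive the remaining statements from published ones.

*Second half of (F3).* In (H) it is Opdam's Paley–Wiener theorem [O, §§8, 9] when $\Gamma$ is the sum of a set $\operatorname{co}(\xi)$ and a ball in $R^\perp$. In general, cut the Euclidean inverse transform of $\phi$ into small pieces. Each is supported in such a set, contained in $\Gamma+B_\varepsilon$. Let $\varepsilon\to0$.

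In (D) it is known for balls [J2]. Let $f$ be smooth and supported in $B_\varepsilon$, let $\xi\in\Gamma$, and put $v_t=(e^{-it\langle\cdot,\xi\rangle}\hat f)^\vee\in C_c^\infty$. Then $\partial_tv_t=-T_\xi v_t$, where $T_\xi$ is the Dunkl operator. This operator is skew-symmetric and obeys the Leibniz rule when one factor is invariant. So, for smooth real invariant $h$,
$$\frac d{dt}\|e^hv_t\|_2^2=2\int(\partial_\xi h)|e^hv_t|^2dm.$$
Take $h=\log\sum_we^{s\langle w\omega,\cdot\rangle}$, for which $\partial_\xi h\le s\max_\Gamma\langle\omega,\cdot\rangle$. Letting $s\to\infty$ for each $\omega$ gives $\operatorname{supp}v_1\subset\Gamma+B_\varepsilon$. Integrating in $\xi$ gives the same for $(\phi\hat f)^\vee$. Now let $f$ run through an approximate identity.

*Proof of (F4).* By dyadic summation and (1) below, it suffices to bound $\int_{|\lambda|\le1/r}|e_x|^2d\nu$ by $C/m(x+B_r)$. In (D) this is [DH, (3.6)].

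In (H), consider the Dirichlet form $\int|\nabla f|^2dm$ on the closed chamber. The measure is doubling for radii at most $1$, by (1). Balls in the chamber are convex and $m$ is log-concave there, so the Poincaré inequality holds on each ball of radius $r$ with constant $Cr^2$ [FNT]. These two properties imply the parabolic Harnack inequality, and hence the heat kernel bound $h_{r^2}(x,x)\lesssim m(x+B_r)^{-1}$ [St].

The generator extends $m^{-1}\operatorname{div}(m\nabla)$ on $C_c^\infty(V)^W$. The transform turns this operator into multiplication by $-|\lambda|^2-|\rho|^2$ on $\mathcal P^W$, which is essentially self-adjoint. So $h_t(x,x)$ is a constant multiple of $\int e^{-t(|\lambda|^2+|\rho|^2)}|e_x|^2d\nu$, and (F4) follows.

### Volumes

For $A=-A\subset R$, let $A^+$ be its positive part and $\gamma_A=\sum_{A^+}k_\alpha$. Put $\varrho_A=0$ in (D) and $\varrho_A(x)=\frac12\sum_{A^+}k_\alpha|\alpha(x)|$ in (H). Suppressing the dependence on $r$, define
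$$D_A(x)=e^{\varrho_A(x)}\prod_{\alpha\in A^+}\max\Big\{1,\frac{\min(|\alpha(x)|,r_0)}r\Big\}^{k_\alpha}.$$
Write $D=D_R$ and $\varrho=\varrho_R$. Both are $W$-invariant. Directly from the definitions,
$$m(x)\lesssim r^{2\gamma}D(x)^2\asymp r^{-n}m(x+B_r),\tag{1}$$
$$D(x')\lesssim e^{\varrho(x')-\varrho(x)}\big(1+d(x,x')/r\big)^\gamma D(x).\tag{2}$$

### Separating orbits

There is $c_0>0$ such that, for all $x,x'$,
$$\operatorname{dist}(x',\operatorname{co}(x))\ge c_0d(x,x')\quad\text{or}\quad\operatorname{dist}(x,\operatorname{co}(x'))\ge c_0d(x,x').\tag{3}$$
Indeed, the chamber spans $V$, so some dominant unit vector $\omega$ satisfies $|\langle\omega,x_+-x'_+\rangle|\ge c_0d(x,x')$. Moreover $\langle\omega,x_+\rangle=\max_{\operatorname{co}(x)}\langle\omega,\cdot\rangle$.

Since $\overline{(\phi e_x)^\vee(z)}=(\bar\phi e_z)^\vee(x)$, (F3) and (3) give
$$(\phi e_x)^\vee(z)=0\quad\text{if }\phi\in\mathcal P(B_s)\text{ and }d(x,z)>s/c_0.\tag{4}$$

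Fix a real radial $\Phi\in\mathcal P$ with $\Phi(0)=1$, and put
$$P_r(z,x)=(\Phi(r\cdot)e_x)^\vee(z),\qquad u_r=u_r^{x,y}=(\Phi(r\cdot)^3e_xe_y)^\vee.$$
By Cauchy–Schwarz, (F4), (1), (2) and (4),
$$|P_r(z,x)|\,m(z)\le Cr^{-n}\mathbf 1_{\{d(x,z)\le Cr\}}.\tag{5}$$
The function $u_r$ is real, smooth, and supported in $\operatorname{co}(x)+\operatorname{co}(y)+B_{Cr}$. If $\mu_{x,y}$ exists, inversion shows that $u_r\,dm\to\mu_{x,y}$ in distributions as $r\to0$. This proves uniqueness. For existence, it suffices by weak compactness to bound $\|u_r\|_{L^1(m)}$ along a sequence $r\to0$.

### Reduction to positive multiplicities

Removing the roots with $k_\alpha=0$ leaves a root system $R'$. It changes neither the Dunkl kernel nor Opdam's nonsymmetric function. In (H) we therefore have $F_\zeta(x)=|W|^{-1}\sum_wF'_\zeta(wx)$, where $F'$ belongs to $R'$. Given Theorem 1 for $R'$, the measure $|W|^{-2}\sum_{w,w'}\mu'_{wx,w'y}$ is $W$-invariant by uniqueness, and it proves Theorem 1 for $R$. **In §§3–6 we assume all $k_\alpha>0$.**

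## 3. Descent to parabolic subgroups

Assume $R$ spans $V\ne0$. A *maximal parabolic subgroup* is the stabilizer $L$ of a vector $\omega\ne0$ for which $R_L=R\cap\omega^\perp$ spans $\omega^\perp$. Objects attached to $(R_L,k)$ on the whole space $V$ carry the label $L$. Put
$$A=R\setminus R_L,\qquad \pi=\pi_L=\prod_{\alpha\in A}\alpha.$$
Then $\pi$ is $L$-invariant and $D=D_LD_A$.

*The polynomials $\pi_L$ have no common zero in $V_{\mathbb C}\setminus\{0\}$.* Indeed, the roots vanishing at $\lambda\ne0$ do not span $V$, so they all lie in some $R_L$.

Define the $L$-invariant function $q_r$ by
$$d\nu(\lambda)=r^{-2\gamma_A}q_r(r\lambda)\,d\nu_L(\lambda).$$
It is a constant times $\prod_{A^+}r^{2k_\alpha}\theta_\alpha(\alpha(\lambda)/r)$. Each $\theta_\alpha$ is holomorphic and zero-free in $|\operatorname{Im}t|<|\operatorname{Re}t|$. In case (H), in that region, Stirling's formula gives $|\theta_\alpha(t)|\asymp|t|^{2k_\alpha}$ for $|t|\ge1$, and $|t|^2\lesssim|\theta_\alpha(t)|\lesssim1$ for $|t|\le1$. So in both cases
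$$|r^{2k_\alpha}\theta_\alpha(t/r)|^{\pm1}\lesssim(|t|+|t|^{-1})^{2k_\alpha+2}.$$
With $\sigma(\lambda)=\min(1,\min_A|\alpha(\lambda)|)$, Cauchy's estimates give
$$|\partial^\beta(q_r^{\pm1})(\lambda)|\le C^{|\beta|+1}\beta!\,(1+|\lambda|)^C\sigma(\lambda)^{-C-|\beta|}.\tag{6}$$
Fix integers $j,M$ such that
$$|\pi|^j(q_r^{1/2}+q_r^{-1/2})(1+|\lambda|)^a\lesssim(1+|\lambda|)^M.$$
Define
$$[g]_N=\max_{|\beta|\le N+n+1}\sup_\lambda(1+|\lambda|)^{M+n+1}|\partial^\beta g(\lambda)|,$$
$$J_\chi(x,x')=\int\chi(r\lambda)\,e_x(\lambda)\,\overline{e^L_{x'}(\lambda)}\,d\nu_L(\lambda).$$

**Lemma 4.** *Suppose $\chi/\pi^j$ and $\chi/(\pi^jq_r)$ extend to rapidly decreasing functions of class $C^{N+n+1}$. Then*
$$|J_\chi(x,x')|\le C^{N+1}\Big(\Big[\frac\chi{\pi^j}\Big]_N+\Big[\frac\chi{\pi^jq_r}\Big]_N\Big)\frac{r^{-n-2\gamma_L}}{D(x)D_L(x')}\Big(1+\frac{d(x,x')}r\Big)^{-N},$$
*with $C$ independent of $N$ and $\chi$.*

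*Proof.* Cauchy–Schwarz, together with (F4) and (1) for both $W$ and $L$, gives for every $g$
$$|J_{\pi^jg}(x,x')|+|J_{\pi^jq_rg}(x,x')|\lesssim\frac{r^{-n-2\gamma_L}}{D(x)D_L(x')}\sup_\lambda(1+|\lambda|)^M|g(\lambda)|.\tag{7}$$
Put $s=c_0d(x,x')/(2r)$. If $s\le1$, (7) proves the lemma, so let $s>1$.

Let $g$ be either of the two quotients, and let $\check g$ be its Euclidean inverse transform, which is smooth. Integration by parts gives
$$|\partial^\beta\check g(\xi)|\le C^{N+1}[g]_N(1+|\xi|)^{-N-n-1}\qquad(|\beta|\le M).$$
Cutting off $\check g$ smoothly between the radii $s/2$ and $s$, we get $g=g_0+g_1$ with
$$g_0\in\mathcal P(B_s),\qquad\sup(1+|\lambda|)^M|g_1|\le C^{N+1}[g]_Ns^{-N}.$$

If the first alternative in (3) holds, take $g=\chi/\pi^j$. Then $(\pi^jg_0)(r\cdot)e_x\in\mathcal P(\operatorname{co}(x)+B_{rs})$. Hence $J_{\pi^jg_0}(x,x')=0$ by (F3) for $L$.

If the second holds, take $g=\chi/(\pi^jq_r)$. Then
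$$\overline{J_{\pi^jq_rg_0}(x,x')}=r^{2\gamma_A}\big((\pi^j\bar g_0)(r\cdot)e^L_{x'}\big)^\vee(x)=0$$
by (F3) for $W$, since the function in parentheses lies in $\mathcal P(\operatorname{co}(x')+B_{rs})$.

In either case, apply (7) to $g_1$. ∎

## 4. The support theorem

This section does not use the existence of $\mu_{x,y}$. For compactly supported $f,g,h\in L^2(m)$, put
$$\Lambda(f,g,h)=\int\hat f\,\hat g\,\overline{\hat h}\,d\nu.$$
This is bounded by a constant times the $L^1$ norm of any one argument and the $L^2$ norms of the other two.

Let $S\subset V^3$ be the complement of the union of all products $U_1\times U_2\times U_3$ of $W$-invariant open sets on which $\Lambda$ vanishes. The set $S$ is closed and $W^3$-invariant. Cutting functions into small pieces shows that $\Lambda(f,g,h)=0$ whenever the product of the supports misses $S$. By (F3) and density, every $(x,y,z)\in S$ satisfies
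$$z\in\operatorname{co}(x)+\operatorname{co}(y),\qquad|x|\le|y|+|z|,\qquad|y|\le|x|+|z|.\tag{8}$$
Also $u_r^{x,y}(z)=\Lambda(P_r(\cdot,x),P_r(\cdot,y),P_r(\cdot,z))$. So (4) gives
$$u_r^{x,y}(z)\ne0\ \Longrightarrow\ \operatorname{dist}((x,y,z),S)\le Cr.\tag{9}$$
In particular, if $\mu_{x,y}$ exists and $z$ is in its support, then $(x,y,z)\in S$.

**Proposition 5.** *Let $R$ span $V\ne0$. Let $g_1,g_2,g_3$ be continuous, real, $W$-invariant and positively homogeneous of degree one. If $g_1(x)+g_2(y)+g_3(z)\ge0$ on $S_L$ for every maximal parabolic $L$, then the same holds on $S$.*

*Proof.* Let $\Omega$ be the open $W^3$-invariant set where the inequality fails. We first show that $\Lambda$ has a real analytic density on $\Omega$ with respect to $m^{\otimes3}$.

Fix a point of $\Omega$. Choose a bounded neighbourhood $U$ and $\varepsilon_0>0$ such that $(x',y',z')\in\Omega$ whenever $(x,y,z)\in U$ and $d(x,x'),d(y,y'),d(z,z')\le\varepsilon_0$.

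*Cutoffs.* For each $N\ge1$ there are real functions as follows:

- a radial $\eta_N$, equal to $1$ on $B_1$ and supported in $B_2$;
- $L$-invariant $\vartheta_{L,N}$ and $\chi_{L,N}$, supported in a fixed compact subset of $\{\pi_L\ne0\}$, with $\sum_L\vartheta_{L,N}=1$ on $\{\frac12\le|\lambda|\le2\}$ and $\chi_{L,N}=1$ on $\operatorname{supp}\vartheta_{L,N}$.

They can be chosen with $|\partial^\beta(\cdot)|\le(CN)^{|\beta|}$ for $|\beta|\le2N+n+1$. To see this, start with fixed functions having the listed properties with room to spare; averaging a partition of unity over $W$ gives the invariance. Then convolve $2N+n+1$ times with a radial mollifier of radius $c/N$ (compare [H, §1.4]).

Let $N_i=\lceil\varepsilon2^i\rceil$, with $\varepsilon\in(0,1)$ chosen below, and put $\psi_i(\lambda)=\eta_{N_i}(\lambda)-\eta_{N_{i-1}}(2\lambda)$ for $i\ge1$. With $\psi_0=\eta_{N_0}$ we have $\sum_{i\ge0}\psi_i(2^{-i}\lambda)=1$. Define
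$$K_i(x,y,z)=\int\psi_i(2^{-i}\lambda)\,e_xe_ye_{-z}\,d\nu.$$

*Exponential smallness.* Let $i$ be large, $r=2^{-i}$, $N=N_i$ and $(x,y,z)\in U$. Then
$$K_i(x,y,z)=\sum_Lr^{-2\gamma_A}\int\hat f_1\hat f_2\overline{\hat f_3}\,d\nu_L,\tag{10}$$
where hats denote transforms for $L$, and
$$f_1=J_{\chi_{L,N}}(x,\cdot),\quad f_2=J_{\chi_{L,N}}(y,\cdot),\quad f_3=J_{\psi_i\vartheta_{L,N}q_r}(z,\cdot).$$
The three transforms are uniformly bounded and have $L^2$ norms $O(r^{-C})$.

By (6) and Leibniz's rule, the brackets in Lemma 4 are at most $(CN)^{N+n+1}$. By that lemma and (1), the $L^2(m_L)$ norm of $f_1$ on $\{d(x,\cdot)>\varepsilon_0\}$ is
$$O\big(r^{-C}(C_1Nr/\varepsilon_0)^N\big),$$
with $C_1$ independent of $\varepsilon$. Choose $\varepsilon<\varepsilon_0/(2C_1)$. This norm is then $O(e^{-c/r})$. The same holds for $f_2$ and $f_3$, with $y$ and $z$ in place of $x$.

In (10), replace $f_1,f_2,f_3$ one at a time by their restrictions to the $\varepsilon_0$-neighbourhoods of $Wx,Wy,Wz$. The restrictions have $L^1$ and $L^2$ norms $O(r^{-C})$, so each replacement costs $O(r^{-C}e^{-c/r})$. The final integral vanishes, because the product of the supports lies in $\Omega$, which misses $S_L$. Hence $|K_i|\le Ce^{-c'2^i}$ on $U$.

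*Analyticity.* By (F1), $K_i$ is holomorphic and bounded by $Ce^{C2^i}$ on a fixed complex neighbourhood of $U$. Apply the two-constants theorem on complexified real lines. It gives $|K_i|\le Ce^{-c'2^i/2}$ on a smaller complex neighbourhood of the chosen point, independent of $i$. So $K=\sum_iK_i$ is analytic there, and by dominated convergence it is the density of $\Lambda$.

*Vanishing.* At any point of $\Omega$, one of $g_1(x),g_2(y),g_3(z)$ is negative. Multiply that variable by $t\ge1$. The resulting ray stays in $\Omega$. For large $t$ it violates (8), and so enters an open set on which $K=0$. Thus $K$ vanishes on every component of $\Omega$, and $S\cap\Omega=\emptyset$. ∎

For a finite set $O\subset V$, put $\mathcal N_O(x,t)=\#\{\xi\in O:\langle\xi,x\rangle>t\}$.

**Proposition 6.** *Let $(x,y,z)\in S$, where $R$ need not span $V$.*

1. *For every $W$-orbit $O$ and all real $s,t$, we have $\mathcal N_O(z,s+t)\le\mathcal N_O(x,s)+\mathcal N_O(y,t)$.*
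2. *If $W$ is a Weyl group, then $z\in H(x,y)$.*

*Proof.* We use induction on the rank. Write $V=V_0\oplus V_1$ with $V_1=\operatorname{span}R$. The form $\Lambda$ factors on tensor products, and on $V_0$ it is given by Euclidean convolution. So $z_0=x_0+y_0$ on $S$, and the $V_1$-components lie in the corresponding set for $V_1$. An orbit has constant $V_0$-component, and $V_0$ is the centre of the Lie algebra of $G$. Both assertions therefore reduce to $V_1$. This settles rank zero and lets us assume that $R$ spans $V\ne0$.

For (1), list the numbers $\langle\xi,x\rangle$, $\xi\in O$, as $\ell_1(x)\ge\ell_2(x)\ge\cdots$. The assertion is equivalent to Weyl's inequalities
$$\ell_{i+i'-1}(z)\le\ell_i(x)+\ell_{i'}(y)\qquad(i+i'-1\le|O|).$$
These have the form required in Proposition 5. They hold on each $S_L$: split $O$ into $L$-orbits and add the counting inequalities given by induction.

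For (2), the dominant triples with $z\in H(x,y)$ form a closed convex cone [BS]. So the condition $z\in H(x,y)$ is a family of homogeneous linear inequalities in $(x_+,y_+,z_+)$. The centralizer $G_L$ of $\omega$ is connected with Weyl group $L$, and its Horn sets lie in those of $G$. By induction the inequalities hold on each $S_L$. Apply Proposition 5. ∎

## 5. A volume inequality with a gain

Assume $R$ is irreducible and spans $V$. We define a *thickness* $b(x,y)$.

If $W$ is a Weyl group, extend the inner product to an invariant one on $\mathfrak g=\operatorname{Lie}G$, and put
$$b(x,y)=\inf_\Pi\max_{z\in H(x,y)}\operatorname{dist}(z,W\Pi),$$
where $\Pi$ runs over affine hyperplanes. Otherwise put $b(x,y)=\min(|x|,|y|)$. Set $b_0=\min(b,r_0)$.

The map sending an element of $\mathfrak g$ to its dominant conjugate is $1$-Lipschitz. Hence the Hausdorff distance between $H(x,y)$ and $H(x',y')$ is at most $d(x,x')+d(y,y')$. With either definition of $b$,
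$$|b(x,y)-b(x',y')|\le d(x,x')+d(y,y').\tag{11}$$
Moreover, if $r\ge b(x,y)$, there is an affine hyperplane $\Pi$ with
$$\operatorname{supp}u_r^{x,y}\subset W\Pi+B_{Cr}.\tag{12}$$
For Weyl groups this follows from (9) and Proposition 6(2). Otherwise, if say $|y|\le r$, apply (4) to $\Phi(r\cdot)^3e_y$ and take any $\Pi$ through $x$.

**Lemma 7.** *Let $\delta=\min_\alpha k_\alpha$. For every maximal parabolic $L$ and all $(x,y,z)\in S_L$,*
$$D_A(z)\lesssim D_A(x)D_A(y)\big(1+b_0(x,y)/r\big)^{-\delta}.$$

*Proof.* Let $A_0$ be the set of indivisible roots in $A$, and write $\mathcal N=\mathcal N_{A_0}$. We claim that, for a sufficiently large constant $\kappa\ge2$,
$$\mathcal N(z,\kappa t)<\mathcal N(x,t)+\mathcal N(y,t)\qquad\text{if }0<t<b(x,y)/\kappa.\tag{13}$$

*Weyl groups.* Let $\mathfrak l=\operatorname{Lie}G_L$ and $\mathfrak q=\mathfrak l^\perp$. For $X\in\mathfrak l$, write $\operatorname{rk}X$ for the rank of $\operatorname{ad}X$ on $\mathfrak q$. For $v\in V$, the singular values of this operator are fixed positive multiples of the numbers $|\alpha(v)|$, $\alpha\in A_0$.

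By Proposition 6(2) for $L$, we have $z=\operatorname{Ad}(g)x+\operatorname{Ad}(h)y$ with $g,h\in G_L$. Let $x^0$ be the projection of $x$ onto the common kernel of the roots with $|\alpha(x)|\le t$. Define $y^0$ similarly. Then $|x-x^0|+|y-y^0|\le Ct$. Put $X=\operatorname{Ad}(g)x^0$ and $Y=\operatorname{Ad}(h)y^0$. Since $|X+Y-z|\le Ct$, for large $\kappa$ we have
$$\operatorname{rk}X\le2\mathcal N(x,t),\quad\operatorname{rk}Y\le2\mathcal N(y,t),\quad\operatorname{rk}(X+Y)\ge2\mathcal N(z,\kappa t).$$

Suppose the inequality in (13) fails. Then $\operatorname{rk}(X+Y)\ge\operatorname{rk}X+\operatorname{rk}Y$. The map
$$\mathfrak q\to[\mathfrak q,X]\oplus[\mathfrak q,Y],\qquad Z\mapsto([Z,X],[Z,Y]),$$
has rank at least $\operatorname{rk}(X+Y)$, so it is onto. Since $[\mathfrak g,X]=[\mathfrak l,X]\oplus[\mathfrak q,X]$, and likewise for $Y$, the map
$$(g',h_1,h_2)\mapsto(\operatorname{Ad}(g'h_1)X,\operatorname{Ad}(g'h_2)Y)$$
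from $G\times G_L\times G_L$ to $\operatorname{Ad}(G)X\times\operatorname{Ad}(G)Y$ is a submersion at the identity.

The sum of any pair in its image is conjugate to a point of the hyperplane $\Pi=\{v\in V:\langle\omega,v\rangle=c\}$, where $c=\langle\omega,x^0+y^0\rangle$. By Chevalley's theorem, $\prod_w(\langle w\omega,\cdot\rangle-c)$ extends to an invariant polynomial on $\mathfrak g$. Evaluated on sums, this polynomial vanishes on a nonempty open subset of the connected analytic manifold $\operatorname{Ad}(G)X\times\operatorname{Ad}(G)Y$, hence everywhere on it. Therefore $H(x^0,y^0)\subset W\Pi$, and (11) gives $b(x,y)\le Ct$. This proves (13) for large $\kappa$.

*Other groups.* Here $W$ is $I_2(h)$ with $h\ge5$, $H_3$ or $H_4$. For every maximal parabolic $L'$ we have $|A^+\cap R_{L'}|<|A^+|/2$:

- For $I_2(h)$, the left side is at most $1$ and $|A^+|=h-1$.
- For $H_4$, the left side is at most $15$ and $|A^+|\ge45$.
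- For $H_3$, we have $|R_{L'}^+|\in\{2,3,5\}$ and $|A^+|\in\{10,12,13\}$. Only the case where $L$ and $L'$ both have type $I_2(5)$ needs attention. They then share a root, since any two five-fold axes of the icosahedron lie in a common mirror. So the left side is at most $4$.

If $|x|>\kappa t$ and $\kappa$ is large, the roots with $|\alpha(x)|\le t$ do not span $V$, so they lie in some $R_{L'}$. Hence $\mathcal N(x,t)>|A^+|/2$. The same holds for $y$, while $\mathcal N(z,\kappa t)\le|A^+|$. This proves (13).

*Conclusion.* Put $I(v,t)=\sum_Ok_O\mathcal N_O(v,t)$, summed over the $L$-orbits $O\subset A$. Apply Proposition 6(1) to each orbit and use (13). We get
$$I(z,\kappa t)\le I(x,t)+I(y,t)-\delta\,\mathbf 1_{\{t<b(x,y)/\kappa\}}\qquad(t>0).$$
Now
$$\log D_A(v)=\varrho_A(v)+\int_r^{r_0}I(v,t)\,\frac{dt}t.$$
Replacing $I(z,t)$ by $I(z,\kappa t)$ lowers the integral by at most $\gamma_A\log\kappa$. Finally, $\varrho_A$ is an $L$-invariant seminorm, so $\varrho_A(z)\le\varrho_A(x)+\varrho_A(y)$ by (8) for $L$. The lemma follows. ∎

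## 6. Proof of Theorems 1 and 2

We use induction on the rank. In rank zero, $\mu_{x,y}=\delta_{x+y}$. Kernels and measures factor over orthogonal decompositions. So we may assume that $R$ is irreducible and spans $V$, and that Theorem 1 holds for every maximal parabolic $L$.

### Step 1. One frequency band

**Proposition 8.** *There is an integer $M_1\ge1$ such that, for all radial $\phi_1,\phi_2,\phi_3\in\mathcal P$ and $\psi=|\lambda|^{2M_1}\phi_1\phi_2\phi_3$,*
$$\big\|(\psi(r\cdot)e_xe_y)^\vee\big\|_{L^1(m)}\lesssim\big(1+b_0(x,y)/r\big)^{-\delta}.$$
*The constant may depend on the $\phi_i$.*

*Proof.* Fix an integer $N>n+\gamma+\delta$. By (6), there is an integer $l$ such that Lemma 4 applies to $\pi^l\phi$ and to $\pi^lq_r\phi$ for every Schwartz function $\phi$, with brackets bounded uniformly in $r$.

The $\pi_L$ have no common nonzero complex zero. By the Nullstellensatz, $\langle\lambda,\lambda\rangle^{M_1}=\sum_L\pi_L^{3l}a_L$ for some $M_1$ and some polynomials $a_L$. So it suffices to fix $L$ and replace $\psi$ by $\chi_1\chi_2\chi_3$, where
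$$\chi_1=\pi^l\phi_1,\qquad\chi_2=\pi^l\phi_2,\qquad\chi_3=\pi^la_L\phi_3.$$
All three belong to $\mathcal P$, and $\chi_1,\chi_2$ are $L$-invariant.

*From $W$ to $L$.* By inversion for $L$,
$$\chi_1(r\lambda)e_x(\lambda)=\int J_{\chi_1}(x,x')\,e^L_{x'}(\lambda)\,dm_L(x').\tag{14}$$
By (F3), the integrand is supported in $\operatorname{co}(x)+B_{Cr}$. There $\varrho(x')\le\varrho(x)+C$. Thus Lemma 4, (1) and (2) give
$$|J_{\chi_1}(x,x')|\,D_A(x')\,m_L(x')\lesssim r^{-n}\big(1+d(x,x')/r\big)^{\gamma-N}.\tag{15}$$
The same statements hold for $\chi_2$ and $y$.

*From $L$ to $W$.* We have
$$(\chi_3(r\cdot)e^L_{z'})^\vee(z)=r^{-2\gamma_A}\overline{J_{\bar\chi_3q_r}(z,z')}.$$
This is supported in $\operatorname{co}(z')+B_{Cr}$. By Lemma 4, (1) and (2), its modulus times $m(z)$ is at most $Cr^{-n}D_A(z')(1+d(z,z')/r)^{\gamma-N}$. Hence
$$\big\|(\chi_3(r\cdot)e^L_{z'})^\vee\big\|_{L^1(m)}\lesssim D_A(z').$$

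*Multiplication in $L$.* Insert $e^L_{x'}e^L_{y'}=\int e^L_{z'}\,d\mu^L_{x',y'}(z')$. The measures have uniformly bounded variation by induction, and $(x',y',z')\in S_L$ on their supports. Lemma 7 therefore gives
$$\big\|(\chi_3(r\cdot)e^L_{x'}e^L_{y'})^\vee\big\|_{L^1(m)}\lesssim D_A(x')D_A(y')\big(1+b_0(x',y')/r\big)^{-\delta}.$$
By (11), the last factor is at most
$$\big(1+b_0(x,y)/r\big)^{-\delta}\big(1+d(x,x')/r\big)^\delta\big(1+d(y,y')/r\big)^\delta.$$
Integrate in $x'$ and $y'$ using (14) and (15). The integrals are uniformly bounded because $N>n+\gamma+\delta$. ∎

Now choose $\Phi=1-(1-\Phi_0)^{M_1}$, where $\Phi_0\in\mathcal P$ is real and radial with $\Phi_0(0)=1$. For a fixed $Q>1$, consider
$$\Phi(\lambda)-\Phi(Q\lambda)\quad\text{and}\quad\Phi(\lambda)\big(1-\Phi(Q\lambda)\big).$$
These are radial elements of $\mathcal P$ vanishing to order $2M_1$ at the origin. So each is $|\lambda|^{2M_1}$ times a radial element of $\mathcal P$. Factoring a difference of cubes and applying Proposition 8, we obtain
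$$\|u_r-u_{2r}\|_1\lesssim\big(1+b_0(x,y)/r\big)^{-\delta},\tag{16}$$
$$\big\|u_r-(\Phi(Qr\cdot)\hat u_r)^\vee\big\|_1\le C_Q.\tag{17}$$

### Step 2. Scales above the thickness

Let $b(x,y)\le r\le r_0/Q$. By (12), $u_r$ is supported in a set $Z=W\Pi+B_{Cr}$. Put
$$v=(\Phi(Qr\cdot)\hat u_r)^\vee=\int P_{Qr}(\cdot,z')\,u_r(z')\,dm(z').$$
By (5), for every $z'$,
$$\int_Z|P_{Qr}(z,z')|\,dm(z)\le C(Qr)^{-n}\,r\,(Qr)^{n-1}=C/Q,$$
with $C$ independent of $Q$. Fix $Q>1$ so that $C/Q\le\frac12$. Then
$$\|u_r\|_1\le\|u_r-v\|_1+\int_Z|v|\,dm\le C_Q+\tfrac12\|u_r\|_1.$$
The left side is finite, so
$$\|u_r\|_1\le2C_Q\qquad\text{if }b(x,y)\le r\le r_0/Q.\tag{18}$$

### Step 3. The unit scale in case (H)

Let $r=1/Q$. We show that $\|u_r\|_1\lesssim1$ for all $x,y$.

Here $\varrho(\xi)=\langle\rho,\xi_+\rangle$ is a norm and $\rho$ is regular. If $\xi\in\operatorname{co}(v)$, then $v_+-\xi_+$ is a nonnegative combination of simple roots. Therefore $d(v,\xi)\lesssim\varrho(v)-\varrho(\xi)$, and Lebesgue measure satisfies
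$$\big|\{\xi\in\operatorname{co}(v)+B_C:\varrho(\xi)\ge\varrho(v)-t\}\big|\lesssim t^n\qquad(t\ge1).\tag{19}$$

We use two known estimates: $|F_\zeta|\le F_{\operatorname{Re}\zeta}$ [Sc], and $F_\zeta(y)\asymp e^{\langle\zeta-\rho,y_+\rangle}$ for fixed regular dominant $\zeta$ [NPP, Theorem 3.4].

Write $\Phi(r\lambda)^2e_y(\lambda)=\int g(\xi)e^{-i\langle\lambda,\xi\rangle}d\xi$. The function $g$ is smooth, invariant and supported in $\operatorname{co}(y)+B_C$. Shift the contour in Euclidean Fourier inversion to $V+i\rho/2$. By invariance,
$$|g(\xi)|\lesssim e^{-\varrho(\xi)/2}F_{\rho/2}(y)\lesssim e^{-\varrho(\xi)/2-\varrho(y)/2}.$$

Put $T=\varrho(x)+\varrho(y)$, and choose $C_2$ with $\Phi(r\cdot)\in\mathcal P(\{\varrho\le C_2\})$. For an integer $t\ge1$, split $g=g_0+g_1$ with a smooth cutoff, so that $|g_1|\le|g|$ and
$$\operatorname{supp}g_0\subset\{\varrho\le\varrho(y)-t-C_2\},\qquad\operatorname{supp}g_1\subset\{\varrho\ge\varrho(y)-t-C_2-1\}.$$
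By (F3), the contribution of $g_0$ to $u_r$ is supported in $\{\varrho\le T-t\}$. By (19), $\int|g_1|\,d\xi\lesssim t^ne^{-\varrho(y)+t/2}$. Hence (F2) and (F4) give
$$\|u_r\mathbf 1_{\{\varrho>T-t\}}\|_2\le\int|g_1|\,d\xi\cdot\|\Phi(r\cdot)e_x\|_{L^2(\nu)}\lesssim t^ne^{-T+t/2}.$$

The support of $u_r$ lies in $\operatorname{co}(x_++y_+)+B_C$. Divide it into the shells $T-t<\varrho\le T-t+1$, omitting the upper restriction when $t=1$. By (19), the $t$-th shell has $m$-measure $\lesssim t^ne^{2(T-t)}$. By Cauchy–Schwarz,
$$\|u_r\|_1\lesssim\sum_{t\ge1}t^{3n/2}e^{-t/2}<\infty.$$

### Step 4. Summation

Consider the scales $r=2^{-i}/Q$, with $i\in\mathbb Z$ in (D) and $i\ge0$ in (H). Step 2 bounds $\|u_r\|_1$ at all such scales with $r\ge b(x,y)$. Step 3 bounds it at the largest scale in (H). All remaining scales satisfy $r<b_0(x,y)$, and over these the right side of (16) has a uniformly bounded sum. Thus $\|u_r\|_1$ is bounded independently of $i$, $x$ and $y$.

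Let $\mu_{x,y}$ be a weak limit point of $u_r\,dm$ as $r\to0$. For $r\le1$ the supports lie in a fixed compact set, and
$$\int e_z(\lambda)u_r(z)\,dm(z)=\Phi(r\lambda)^3e_x(\lambda)e_y(\lambda)\qquad(\lambda\in V_{\mathbb C}).$$
Passing to the limit proves Theorem 1. ∎

The support statement of Theorem 2 follows from (9) and Proposition 6(2). Now let $R$ be irreducible and span $V$. If $H(x,y)$ has interior, then $b(x,y)>0$. By (16), $u_r$ then converges in $L^1(m)$ along the dyadic scales, so $\mu_{x,y}$ is absolutely continuous. Otherwise $H(x,y)$ is a finite union of convex sets with empty interior. It is then a null set carrying the nonzero measure $\mu_{x,y}$. ∎

## 7. Proof of Corollary 3

**(1)** Theorem 1 gives $\|\tau_xf\|_\infty\le C\|f\|_\infty$. For test functions, inversion gives $\tau_xf=(\overline{e_x}\hat f)^\vee$. So the adjoint of $\tau_x$ is $\tau_{-x}$, and duality gives the $L^1$ bound. Interpolation gives the other $L^p$ bounds. On all of $L^\infty$, $\tau_x$ is defined by duality.

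Next,
$$f*g(z)=\int\tau_{-x}f(z)\,g(x)\,dm(x)=\int\tau_zf(-x)\,g(x)\,dm(x).$$
Thus $g\mapsto f*g$ maps $L^1$ to $L^p$ and $L^{p'}$ to $L^\infty$, with norms at most $C\|f\|_p$. Interpolation gives Young's inequality.

**(2)** By (1), $L^1(m)^W$ is a commutative Banach algebra. The transform identifies its dense subalgebra $C_c^\infty(V)^W$ with $\mathcal P^W$.

Let $\chi$ be a character, viewed on $\mathcal P^W$, and choose $\phi_0$ with $\chi(\phi_0)=1$. Then $q\mapsto\chi(q\phi_0)$ is a character of the algebra of invariant polynomials. So there is $\lambda_0\in V_{\mathbb C}$ such that $\chi(q\phi)=q(\lambda_0)\chi(\phi)$ for all invariant polynomials $q$ and all $\phi\in\mathcal P^W$.

Suppose $\phi(\lambda_0)=0$. A test function with integral zero is the divergence of a compactly supported smooth field. Hence $\phi=\sum_i\ell_i\phi_i$, with $\phi_i\in\mathcal P$ and affine functions $\ell_i$ vanishing at $\lambda_0$. It follows that $\phi^{|W|}=\prod_ww\phi$ is a $\mathcal P$-linear combination of polynomials vanishing on $W\lambda_0$.

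By the Nullstellensatz, some power of $\phi$ equals $\sum_iq_i\psi_i$, where $\psi_i\in\mathcal P$ and the $q_i$ are invariant polynomials vanishing at $\lambda_0$. Averaging over $W$, we may take the $\psi_i$ invariant. Thus $\chi(\phi)=0$.

So $\chi$ is proportional to evaluation at $\lambda_0$. Being multiplicative, it equals that evaluation: $\chi(f)=\int fF_{-i\lambda_0}\,dm$. Such a functional is continuous on $L^1(m)^W$ exactly when $F_{-i\lambda_0}$ is bounded. By [NPP, Theorem 4.2], $F_\zeta$ is bounded exactly when $\zeta\in\operatorname{conv}(W\rho)+iV$. ∎
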